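\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\def\cdh{{\mathrm{cdh}}}
\newcommand{\cF}{\mathcal F}
\newcommand{\cT}{\mathcal T}
\newcommand{\mfm}{\mathfrak{m}}
\newcommand{\mfn}{\mathfrak{n}}
\newcommand{\uH}{\underline{HH}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\def\Spec{\operatorname{Spec}}
\def\Perf{\operatorname{Perf}}
\def\Ext{\operatorname{Ext}}
\def\Tr{\operatorname{Tr}}
\def\dlog{\operatorname{dlog}}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}

\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{ex}[equation]{Example}

\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}
\newtheorem{question}[equation]{Question}

\begin{document}

\title[$K$-regularity and smoothness]
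{$K$-regularity and smoothness in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that Vorst's $K$-regularity bound can be roughly halved in
positive characteristic. An affine scheme of finite type and dimension
$d$ over a perfect field of characteristic $p$ is smooth if it is
$K_q$-regular for some $q$ with $d/2+1<q<p$. Nothing is assumed about
the singularities, and the proof does not use resolution.
\end{abstract}
\maketitle

A commutative ring $A$ is called {\it $K_q$-regular} when the groups
$NK_i(A)=K_i(A[t])/K_i(A)$ vanish for every $i\le q$. Regular rings have
this property for all $q$. Vorst \cite{Vorst} conjectured a converse: for
$d$-dimensional algebras of finite type over a field, $K_{d+1}$-regularity
forces regularity. Corti\~nas, Haesemeyer and Weibel \cite{CHW} settled
the case of characteristic zero. Over perfect fields of characteristic
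$p$ the conjecture is a theorem of Kerz, Strunk and Tamme \cite{KST};
Geisser and Hesselholt \cite{GH} had earlier treated this case assuming
resolution of singularities.

In characteristic zero, the bound $d+1$ has since been lowered for
several classes of singularities. Haesemeyer and Weibel \cite{HW} showed
that $K_2$-regular affine varieties are normal. Using Hodge theoretic
work of Musta\c t\u a and Popa \cite{MP}, they also showed that an affine
local complete intersection is regular once it is $K_q$-regular for some
$q\ge d/2+1$. Shen \cite{Shen} then proved that $q=2$ is enough for local
complete intersections, and there are similar results for toric varieties
\cite{HH} and quotient singularities \cite{SS}.

In this paper, we prove a bound of the Haesemeyer--Weibel type in
positive characteristic, for arbitrary singularities
(Theorem \ref{thm:local}). The best bound we know of in the literature
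for this setting is Vorst's.

\begin{thm}\label{thm A}
Let $X$ be an affine scheme of finite type and dimension $d$ over a
perfect field of characteristic $p>0$. If $X$ is $K_q$-regular for some
$q$ with $d/2+1<q<p$, then $X$ is smooth.
\end{thm}

\begin{ex}
Let $p\ge5$. By Theorem \ref{thm A}, $K_3$-regular affine threefolds and
$K_4$-regular affine fivefolds are smooth. To apply \cite{KST} one needs
$K_4$-regularity and $K_6$-regularity, respectively.
\end{ex}

\begin{rem}
For odd $d$, the lower bound on $q$ is that of \cite[Theorem 0.3]{HW};
for even $d$ it is larger by one. We do not decide whether
$K_2$-regularity always implies regularity, and we say nothing when
$p\le\lfloor d/2\rfloor+2$. See the questions at the end of
section \ref{sec:main}.
\end{rem}

The factor $1/2$ comes from duality, which pairs forms of degree $j$ with
forms of degree $d-j$. We obtain this duality from the class of the
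diagonal in $X\times X$ (section \ref{sec:diagonal}). That requires a
K\"unneth formula for the $cdh$ version of Hochschild homology, which is
easy given resolution of singularities; section \ref{sec:kunneth} gives a
proof without it. As in \cite{KST}, valuation rings take the place of
smooth schemes.

\section{$K$-regularity and Hochschild homology.}\label{sec:HH}

In this section we translate $K$-regularity into a statement about
Hochschild homology. For the corresponding results in characteristic
zero, see \cite{CHW} and \cite{CHWW}.

Throughout the paper, $k$ is a perfect field of characteristic $p>0$.
Rings are commutative $k$-algebras, and $\otimes$, $\Omega^*$ and $HH$ are
taken over $k$. Tensor products of complexes are derived, and we write
$\pi_i$ for homology.

A presheaf of spectra on quasi-compact quasi-separated $k$-schemes is
{\it finitary} if it turns cofiltered limits with affine transition maps
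into colimits. Such a presheaf $E$ is determined by its restriction to
schemes of finite type. We write $\underline E$ for the finitary
extension of the $cdh$ sheafification of this restriction. We use the
following facts, for which see \cite[\S2]{EHIK}. The sheaf condition is a
Mayer--Vietoris condition, so $cdh$ sheaves are closed under colimits.
Over a base of finite type, or over a valuation ring of finite rank, a
finitary $cdh$ sheaf is zero if it vanishes on valuation rings. The $cdh$
cohomological dimension of a scheme of finite type is at most its
dimension.

Let $\cT$ and $\cF$ be the fibers of $THH\to\underline{THH}$ and of
$HH\to\uH$. B\"okstedt periodicity (see \cite[\S6]{BMS}) gives a cofiber
sequence
\begin{equation}\label{eq:bok}
\Sigma^2\cT\to\cT\to\cF.
\end{equation}

The next lemma collects known results about valuation rings.

\begin{lem}\label{lem:val}
Let $V$ be a valuation ring containing $k$.
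\begin{enumerate}
\item[(a)] The cotangent complex of $V/k$ is a flat module in degree
zero \cite[6.5.8, 6.5.21]{GR}. Hence $HH_j(V)=\Omega^j_V$, and this
module is torsion free.
\item[(b)] Smooth $V$-algebras are $K_q$-regular for all $q$
\cite[\S2]{AMM}.
\item[(c)] $V$ is a filtered colimit of smooth $k$-algebras if it is a
field or a discrete valuation ring (N\'eron--Popescu), or if it is
perfect \cite{Temkin}, \cite[4.1.1]{AD}.
\end{enumerate}
\end{lem}

The following construction is modeled on the description of $THH$ as $TR$
modulo Verschiebung in \cite{AN}. Stable $\infty$-categories can be
tensored with spaces, and $\Perf(B)\otimes S^1=\Perf(B[t^{\pm1}])$.

\begin{defn}
If $E$ is a localizing invariant, $\Phi E(\mathcal C)$ denotes the cofiber
of the map
\[
E(\mathcal C\otimes S^1)_{hC_p}\to E\bigl(\mathcal C\otimes(S^1/C_p)\bigr),
\]
where $C_p$ acts on $S^1$ by rotation. We put $\Phi E(X)=\Phi E(\Perf X)$.
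\end{defn}

Thus $\Phi K$ is finitary and is a module over $K$. It has transfers for
finite flat maps, and these satisfy the projection formula. By the
Fundamental Theorem, the cofiber $N$ of the assembly map
$K(B)\wedge S^1_+\to K(B[t^{\pm1}])$ is $NK(B)\oplus NK(B)$. Since
$(S^1)_{hC_p}=S^1/C_p$, there is a cofiber sequence
\begin{equation}\label{eq:Phi}
N_{hC_p}\to N\to\Phi K(B).
\end{equation}

\begin{prop}\label{prop:Phi}
There is a natural equivalence of $K(B)$-modules
\[
\Phi K(B)\simeq\bigoplus_{w\in\Z,\ p\nmid w}\Sigma\cT(B),
\]
where $K(B)$ acts on $\cT(B)$ through the Dennis trace.
\end{prop}

\begin{proof}
Both sides are finitary, so we may work with schemes of finite type. The
fiber of $K\to TC$ is a $cdh$ sheaf \cite[Theorem E]{LT}, and hence so is
the fiber of $\Phi K\to\Phi TC$. The sheafification of $\Phi K$ is zero,
by \eqref{eq:Phi} and Lemma \ref{lem:val}(b). Therefore $\Phi K$ is the
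fiber of the map from $\Phi TC$ to its sheafification. It remains to
identify $\Phi TC(B)$ with $\bigoplus_{p\nmid w}\Sigma THH(B)$.

As cyclotomic spectra, and naturally in the circle,
$THH(\Perf(B)\otimes S^1)=THH(B)\wedge LS^1_+$, where $L$ denotes the
free loop space \cite[IV.3]{NS}. A loop in $S^1/C_p$ lifts to $S^1$
exactly when $p$ divides its degree $w$, and then its lifts form a free
$C_p$-orbit. For $w\ne0$, the loops of degree $w$ form a space equivalent
to $S^1/C_{|w|}$, with its usual circle action. Hence
\[
M:=\Phi THH(B)=\bigoplus_{p\nmid w}THH(B)\wedge(S^1/C_{|w|})_+
\simeq\Bigl(\bigoplus_{p\nmid w}THH(B)\Bigr)\wedge S^1_+,
\]
because each such $w$ is invertible in $k$. The functor $TC$ lowers the
connectivity of these cyclotomic spectra by at most one, and $BC_p$ has
finite skeleta. So $TC$ commutes with the homotopy orbits, and
$\Phi TC(B)=TC(M)$. Since the circle action on $M$ is induced, its Tate
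constructions vanish, and
$TC(M)=M^{hS^1}=\bigoplus_{p\nmid w}\Sigma THH(B)$. These identifications
are linear over $TC(B)$, which acts on the last term through $THH(B)$.
\end{proof}

\begin{cor}\label{cor:F}
Let $B$ be a ring.
\begin{enumerate}
\item[(a)] If $B$ is $K_q$-regular, then $\pi_i\cT(B)=\pi_i\cF(B)=0$ for
$i<q$.
\item[(b)] Suppose that $f\in B$ is a nonzerodivisor in $B$ and in a
$B$-algebra $B'$, and that $B/f\cong B'/f$. Then $\cT(B)\to\cT(B[1/f])$
and $\cT(B')\to\cT(B'[1/f])$ have the same fiber. The same holds for
$\cF$.
\item[(c)] If $P$ is smooth over $k$, then
$\cF(B\otimes P)\simeq\cF(B)\otimes HH(P)$. If $B'$ is ind-\'etale over
$B$, then $\cF(B')\simeq\cF(B)\otimes_BB'$.
\end{enumerate}
\end{cor}

\begin{proof}
Part (a) follows from Proposition \ref{prop:Phi}, \eqref{eq:Phi} and
\eqref{eq:bok}. The assertion of (b) holds for $K$-theory by Karoubi's
theorem \cite[V.7.5]{WK}. It passes to $\Phi K$, and then to $\cT$ and
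$\cF$.

The formulas in (c) hold for $HH$, so it suffices to prove them for
$\uH$. The map $\uH(Y)\otimes HH(P)\to\uH(Y\otimes P)$ is a map of
finitary $cdh$ sheaves in $Y$. It is an equivalence on valuation rings,
by (a) and Lemma \ref{lem:val}(b). For the second formula, reduce to $B$
of finite type and $B'$ \'etale, and apply the same argument to the map
$\uH(Y)\otimes_BB'\to\uH(Y\otimes_BB')$ of sheaves on $B$-schemes.
\end{proof}

\section{A K\"unneth formula.}\label{sec:kunneth}

The goal of this section is the formula
$\uH(X\times Y)\simeq\uH(X)\otimes\uH(Y)$. The main point is that
$\cF(V\otimes W)=0$ for valuation rings $V$ and $W$. By
Lemma \ref{lem:val} and Corollary \ref{cor:F}(a), we already know that
\begin{equation}\label{eq:easy}
\cT(V\otimes W)=0\quad
\text{if $V$ is a field, is discrete, or is perfect.}
\end{equation}

In the next four lemmas, $V$ is a complete non-discrete valuation ring of
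rank one. We write $\mfm$ for its maximal ideal, $\kappa$ for its residue
field and $L$ for its fraction field, and we assume that
$[L:L^p]=p^h$ is finite. Note that $\mfm=\mfm^2$.

\begin{lem}\label{lem:flow}
Let $a$ be a nonzero element of $\mfm$.
\begin{enumerate}
\item[(a)] $\Omega^1_V$ has a free submodule of rank $h$ containing
$a\,\Omega^1_V$.
\item[(b)] For every derivation $\partial$ of $V$ there is a $k$-algebra
map $V\to V[[s]]$ which is $v\mapsto v+a\,\partial(v)s$ modulo $s^2$.
\end{enumerate}
\end{lem}

\begin{proof}
The module $\Omega^1_V$ embeds in $\Omega^1_L\cong L^h$. Its image is
bounded, because $d:L\to L^h$ is a linear map of finite dimensional
normed spaces over the complete field $L^p$. Choose
$e_1,\dots,e_h\in\Omega^1_V$ so that $|\det(e_1,\dots,e_h)|$ exceeds
$|a|$ times the supremum of all such values. Cramer's rule gives (a).

By (a), $\mfm$ kills $\Ext^1_V(\Omega^1_V,V)$. Put $b_0=a$, and factor
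$b_{m-1}=a_mb_m$ with $a_m,b_m\in\mfm$ for all $m\ge1$. We construct maps
$\phi_m:V\to V[s]/s^{m+1}$, starting with $\phi_1=1+s\partial$. By
Lemma \ref{lem:val}(a), the obstruction to lifting $\phi_m$ one step lies
in $\Ext^1_V(\Omega^1_V,V)$. Substituting $a_ms$ for $s$ multiplies it by
$a_m^{m+1}$. So $\phi_m(a_ms)$ lifts, and we call the lift $\phi_{m+1}$.
The maps $\phi_m(b_{m-1}s)$ are compatible, and their limit proves (b).
\end{proof}

Now let $W$ be a valuation ring and put $B=V\otimes W$. Suppose that
$\pi_i\cT(B)=0$ for all $i<j$. By \eqref{eq:bok}, the same is true of
$\cF(B)$, and we may set
\[
E=\pi_j\cT(B)=\pi_j\cF(B).
\]
The graded group $\pi_*\cF(B)$ is a module over $\Omega^*_B$.

\begin{lem}\label{lem:top}
$\Omega^h_V\cdot E=0$ in $\pi_{j+h}\cF(B)$.
\end{lem}

\begin{proof}
The module $\Omega^h_V\subset\Omega^h_L$ is generated by the forms
$\theta=\dlog c_1\wedge\dots\wedge\dlog c_h$, where the $c_i$ are units of
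$V$ forming a $p$-basis of $L$. Fix such a form, and an element $u\in E$.
Use the summand $w=1$ in Proposition \ref{prop:Phi} to regard $u$ as an
element of $\pi_{j+1}\Phi K(B)$.

By \eqref{eq:easy}, $u$ vanishes when $V$ is replaced by its perfection.
So it vanishes over $V_1\otimes W$ for some finite $V$-algebra
$V_1\subset V^{1/p^e}$, and we may assume that $V_1$ contains the units
$b_i=c_i^{1/p^e}$. Being torsion free, $V_1$ is free over $V$. Let
$\gamma\in K_h(V)$ be the transfer of $\{b_1,\dots,b_h\}$. The projection
formula shows that $\gamma\cdot u=0$.

The fraction field of $V_1$ is $L(b_1,\dots,b_h)$. Adjoining the $b_i$
one at a time, and using the projection formula again, we see that
$\gamma$ maps to $\{c_1,\dots,c_h\}\in K_h(L)$. Hence the Dennis trace of
$\gamma$ in $HH_h(V)\subset\Omega^h_L$ is $\pm\theta$, and
$\theta\cdot u=0$.
\end{proof}

\begin{lem}\label{lem:almost}
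$\mfm E=0$.
\end{lem}

\begin{proof}
Let $0\ne a\in\mfm$, let $\partial$ be a derivation of $V$, and write
$\iota_\partial$ for contraction with $\partial$. We claim that if
$\theta\in\Omega^*_V$ kills $E$, then so does $a\,\iota_\partial\theta$.

Lemma \ref{lem:flow}(b) provides a $W[s]$-algebra automorphism $\sigma$ of
$B[[s]]$ which is $1+as\partial$ modulo $s^2$. It acts on the cofiber of
$\cF(B[[s]])\to\cF(B((s)))$. By Corollary \ref{cor:F}(b) and (c), the
homotopy of this cofiber is
\[
\pi_*\cF(B)\otimes\bigl(\Omega^*_{k[s^{\pm1}]}/\Omega^*_{k[s]}\bigr).
\]
The elements killed by $s$ form a $\sigma$-stable submodule
$s^{-1}\pi_*\cF(B)\oplus s^{-1}ds\,\pi_*\cF(B)$, whose part of degree $j$
is $s^{-1}E$. It is a module over
\[
\Omega^*_{B[[s]]}/s=\Omega^*_B\oplus ds\,\Omega^*_B,
\]
and $\sigma$ acts on it semilinearly. Therefore $s^{-1}E$ is killed by
$\sigma(\theta)=\theta+a\,ds\wedge\iota_\partial\theta$. This proves the
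claim.

Choose a basis $e_1,\dots,e_h$ of a free submodule as in
Lemma \ref{lem:flow}(a), with dual basis $e_i^*$. Each $ae_i^*$ is a
derivation of $V$. By Lemma \ref{lem:top}, $e_1\wedge\dots\wedge e_h$
kills $E$. Applying the claim $h$ times gives $a^{2h}E=0$. The elements
$a^{2h}$ generate an ideal containing $\mfm$.
\end{proof}

\begin{lem}\label{lem:zero}
$E=0$.
\end{lem}

\begin{proof}
Let $V'$ be a valuation ring over $V$. The ideal $\mfm V'$ is idempotent,
so $V'/\mfm V'$ is a valuation ring or zero. Moreover
$HH(V')\otimes_V\kappa\simeq HH(V'/\mfm V')$. Indeed, if $\mfm V'=0$ this
holds because the derived tensor product $\kappa\otimes_V\kappa$ is
$\kappa$. Otherwise $\Omega^*_{V'}$ is flat over $V$, and
$\Omega^*_{V'}/\mfm=\Omega^*_{V'/\mfm V'}$ because $\mfm=\mfm^2$.

Thus $\uH(Y)\otimes_V\kappa\to\uH(Y\otimes_V\kappa)$ is a map of finitary
$cdh$ sheaves on $V$-schemes which is an equivalence on valuation rings.
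So it is an equivalence. Taking $Y=\Spec B$ and using \eqref{eq:easy}, we
get $\cF(B)\otimes_V\kappa\simeq\cF(\kappa\otimes W)=0$. In degree $j$
this says that $E=\mfm E$. Now apply Lemma \ref{lem:almost}.
\end{proof}

\begin{thm}\label{thm:kunneth}
The product map $\uH(X)\otimes\uH(Y)\to\uH(X\times Y)$ is an equivalence
for all $X$ and $Y$.
\end{thm}

\begin{proof}
Both sides are finitary $cdh$ sheaves in each variable. So it is enough
to show that $\cT(V\otimes W)=0$ for all valuation rings $V$ and $W$. We
may assume that their fraction fields are finitely generated over $k$.
Then $V\otimes W$ is a filtered union of finitely generated algebras of
bounded dimension, so $\cT(V\otimes W)$ is bounded below.

We use induction on the rank of $V$, starting from \eqref{eq:easy}. Choose
$f\ne0$ generating the maximal ideal up to radical. Then $V[1/f]$ has
smaller rank, and the $f$-adic completion $\widehat V$ has rank one.
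Corollary \ref{cor:F}(b), the inductive hypothesis and \eqref{eq:easy}
give $\cT(V\otimes W)\simeq\cT(\widehat V\otimes W)$. If $\widehat V$ is
discrete, we are done by \eqref{eq:easy}. If not, note that its fraction
field $L$ is the completion of a field of finite transcendence degree
over $k$, so that $[L:L^p]$ is finite. By Lemma \ref{lem:zero},
$\cT(\widehat V\otimes W)$ has no lowest nonzero homotopy group. Hence it
is zero.
\end{proof}

\section{The class of the diagonal.}\label{sec:diagonal}

For a smooth proper variety, the Chern character of the diagonal is the
kernel of the identity operator on Hochschild homology; see
\cite{Shk}. On a singular variety the diagonal is not a perfect
complex. In this section we show that its class nevertheless makes sense
in $\uH$, after multiplication by a form vanishing on the singular locus.

Here $k$ is algebraically closed, and $X=\Spec R$ is integral, of finite
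type and of dimension $n$. We write $X_s$ for the reduced singular locus,
and $\uH(X,X_s)$ for the fiber of $\uH(X)\to\uH(X_s)$. Let
$t_1,\dots,t_n\in R$ be a separating transcendence basis of $k(X)$, and
put $z_i=t_i\otimes1-1\otimes t_i$. Let
$\epsilon\in k(X)\otimes_{k(t)}k(X)$ be the idempotent of the diagonal
factor.

\begin{prop}\label{prop:diagonal}
If $y\in R$ vanishes on $X_s$, there is a class
\[
\delta\in\pi_{n+1}\bigl(\uH(X,X_s)\otimes_{k[t]}\uH(X)\bigr)
\]
whose image in $\Omega^*_{k(X)}\otimes_{k(t)}\Omega^*_{k(X)}$ is
$\epsilon\,(dy\otimes1)\wedge dz_1\wedge\dots\wedge dz_n$.
\end{prop}

\begin{proof}
Put $Z=X\times X$ and $Z^\circ=(X\smallsetminus X_s)\times X$. Let
$\Lambda$ be the Koszul dg algebra of $z_1,\dots,z_n$ over $R\otimes R$.
The diagonal $R$ is a $\Lambda$-module. Choose a resolution $Q\to R$ by a
non-negatively graded dg $\Lambda$-module whose terms are finite free
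$R\otimes R$-modules. Its truncation $Q'=Q/(Q_{>n}+\partial Q_{n+1})$ is
another dg $\Lambda$-module resolving $R$. The terms of $Q'$ are locally
free on $Z^\circ$, because there the diagonal is regularly embedded of
codimension $n$.

There is a projective birational map $Z'\to Z$, with $Z'$ integral, which
is an isomorphism over $Z^\circ$ and makes the pullback of $Q'_n$ locally
free modulo torsion: take the closure of $Z^\circ$ in the Grassmannian of
$Q'_n$. Let $P$ be the termwise pullback of $Q'$ to $Z'$, modulo torsion.
It is a bounded complex of vector bundles on which $\Lambda$ acts. So it
defines an $R\otimes R$-linear functor $\Perf(\Lambda)\to\Perf(Z')$, and
we obtain $R\otimes R$-linear maps
\begin{equation}\label{eq:ch}
\Lambda\to HH(\Lambda)\to HH(Z').
\end{equation}

Lift $dy$ to $\pi_1\uH(X,X_s)$, and pull it back to $Z'$ along the first
projection. Let $Z'_s$ be the preimage of $X_s\times X$. Multiplying
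\eqref{eq:ch} by this class gives an $R\otimes R$-linear map
\[
\Lambda[1]\to\uH(Z',Z'_s)\simeq\uH(Z,X_s\times X)
\simeq\uH(X,X_s)\otimes\uH(X).
\]
The first equivalence is $cdh$ descent, and the second is
Theorem \ref{thm:kunneth}. The dual of $\Lambda$ is $\Lambda[-n]$, and
$(M\otimes M')\otimes_{R\otimes R}\Lambda=M\otimes_{k[t]}M'$ for all
complexes $M$ and $M'$ of $R$-modules. So this map is a class $\delta$ in
the stated group.

To find its image, we localize \eqref{eq:ch} at each point of
$\Spec(k(X)\otimes_{k(t)}k(X))$. Away from the diagonal point, $P$ is
acyclic and we get zero. At the diagonal point, $P\simeq\Lambda$ as a dg
$\Lambda$-module. There \eqref{eq:ch} is the pullback, along
$z:Z\to\A^n$, of the corresponding map $k\to HH(k[z])$ for the skyscraper
sheaf at the origin. That map is an element of
$\Ext^n_{k[z]}(k,\Omega^n_{k[z]})=k\cdot dz_1\wedge\dots\wedge dz_n$. It
is nonzero. Indeed, it determines the class of the skyscraper sheaf in
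Hochschild homology with supports at the origin, and taking global
sections sends that class to $1\in HH_0(k)$. After rescaling $\delta$ by
an element of $k^\times$, its image is as stated.
\end{proof}

\section{$K$-regularity implies smoothness.}\label{sec:main}

In this section we prove Theorem \ref{thm A} by ruling out an isolated
singularity. We end with some questions.

Until Theorem \ref{thm:local}, $k$ is algebraically closed, and
$(A,\mfm,F)$ is the strict henselization of a scheme of finite type at a
generic point of its singular locus. Put $d=\dim A$, let $\rho$ be the
transcendence degree of $F/k$, and put $n=d+\rho$. We assume that, for
some $r\ge1$,
\begin{equation}\label{eq:hyp}
n=2r-1,\qquad p>r+1,\qquad \pi_i\cF(A)=0\ \text{ for } i\le r,
\end{equation}
and we will derive a contradiction.

We write $HH_+(A)$ and $\uH_+(A)$ for the fibers of the maps from $HH(A)$
and $\uH(A)$ to $HH(F)=\uH(F)$. We also write $\Omega^j_+$ for the kernel
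of the surjection $\Omega^j_A\to\Omega^j_F$. The fiber of
$HH_+(A)\to\uH_+(A)$ is $\cF(A)$. In particular $\pi_0\uH_+(A)=\mfm$ and
$\pi_1\uH_+(A)=\Omega^1_+$.

The next proof adapts the normality argument of \cite[\S1]{HW}.

\begin{lem}\label{lem:domain}
$A$ is a domain, and $d\ge1$.
\end{lem}

\begin{proof}
Since $A=\pi_0\uH(A)$ is a module over $A_{\mathrm{red}}$, the ring $A$ is
reduced. As it is singular, $d\ge1$. Its punctured spectrum is regular,
so distinct components meet only at the closed point.

If $A$ is not a domain, there are nonzero ideals $I_1$ and $I_2$, each the
annihilator of the other, whose sum is $\mfm$-primary. By $cdh$ descent,
$\uH_+(A)=\uH_+(A/I_1)\oplus\uH_+(A/I_2)$. On $\pi_0$ this shows that
$\mfm=I_1\oplus I_2$. On $\pi_1$ it shows that
$I_1\Omega^1_+\cap I_2\Omega^1_+=0$. Choose minimal generators $y_i$ of
$I_i$. Then $y_1dy_2=-y_2dy_1$ is zero, so $dy_1\wedge dy_2=0$. But $y_1$
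and $y_2$ are independent in $\mfm/\mfm^2\subset\Omega^1_A\otimes_AF$, a
contradiction.
\end{proof}

For $j<p$, the formula
$a_0\otimes\dots\otimes a_j\mapsto a_0\,da_1\wedge\dots\wedge da_j/j!$
defines a natural $A$-linear chain map
\begin{equation}\label{eq:hkr}
HH(A)\to\Omega^j_A[j].
\end{equation}
On $\pi_j$ it is left inverse to the natural map $\Omega^j_A\to HH_j(A)$.

\begin{lem}\label{lem:torsion}
For $j=r-1$ and $j=r$, the module $\Omega^j_+$ is torsion free.
\end{lem}

\begin{proof}
By \eqref{eq:hyp} and \eqref{eq:hkr}, $\Omega^j_A$ injects into
$\pi_j\uH(A)$. By Lemma \ref{lem:val}(a), the descent spectral sequence
filters the latter group by subquotients of
$H^i_\cdh(A,\Omega^{j+i})$, $i\ge0$. The same lemma shows that a section
of the $cdh$ sheaf $\Omega^m$ vanishes if it vanishes at every residue
field. So for $m>n$ this sheaf is zero on schemes of dimension at most
$n$. Every $cdh$ cover of such a scheme has a refinement of dimension at
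most $n$, so the cohomology of the sheaf vanishes too. Thus only the
terms with $i\le n-j\le r$ occur.

Let $\tau\in\Omega^j_+$ be torsion. It vanishes on the punctured spectrum
and at the closed point, so its image in $H^0_\cdh(A,\Omega^j)$ is zero.
Let $g$ be a primitive root modulo $p$. The degree $g$ map of the circle
induces the Adams operation $\psi^g$ on $HH$, which multiplies $m$-forms
by $g^m$. Hence $\prod_{i=1}^r(\psi^g-g^{j+i})$ kills $\tau$. But this
operator multiplies $\tau$ by $\prod_{i=1}^r(g^j-g^{j+i})$, which is
nonzero in $k$ because $r<p-1$.
\end{proof}

Next we choose a Noether normalization. Let $L$ be the fraction field of
$A$. Let $y_1,\dots,y_N$ be minimal generators of $\mfm$, so that $N>d$,
and let $s_1,\dots,s_\rho\in A$ lift a separating transcendence basis of
$F$. The $dy_i$ and $ds_j$ generate $\Omega^1_A$. Let $x_1,\dots,x_d$ be
general $k$-linear combinations of the $y_i$, and add a further general
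combination of the $y_i$ to each $s_j$. Then the $x_i$ generate a
reduction of $\mfm$, and the differentials of
\[
(t_1,\dots,t_n)=(x_1,\dots,x_d,s_1,\dots,s_\rho)
\]
form a basis of $\Omega^1_L$. Let $(S,\mfn,F)$ be the strict henselization
of $k[t]$ at the prime $(x_1,\dots,x_d)$, with fraction field $L_0$. Then
$A$ is finite over $S$, and $L/L_0$ is separable.

For forms $\eta$ and $\beta$ over $L$ whose degrees add up to $n$, put
\[
\langle\eta,\beta\rangle=
\Tr_{L/L_0}\Bigl(\frac{\eta\wedge\beta}{dt_1\wedge\dots\wedge dt_n}\Bigr).
\]
This is a perfect pairing of $L_0$-vector spaces. The following estimate
is of the kind used by Lipman and Teissier \cite{LipT}.

\begin{lem}\label{lem:trace}
If $\eta\in\Omega^a_A$ and $\beta\in\Omega^{n-a}_A$, then
$\langle\eta,\beta\rangle\in S$. If moreover $\eta\in\mfm\,\Omega^a_A$,
then $\langle\eta,\beta\rangle\in\mfn$.
\end{lem}

\begin{proof}
Let $D$ be the local ring of a prime divisor on the blowup of $\Spec S$
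at $\mfn$, and let $D'$ be its integral closure in $L$. Both rings are
regular, so $D'$ is a finite flat local complete intersection over $D$.
Its different is therefore generated by the determinant of
$\Omega^1_D\otimes_DD'\to\Omega^1_{D'}$. Hence the trace carries
$\Omega^n_{D'}$ into $\Omega^n_D$. Letting $D$ run over the localizations
of $S$ at primes of height one proves the first assertion.

Now let $D$ be the local ring of the exceptional divisor. Then
$\Omega^n_D$ is generated by $x_1^{1-d}dt_1\wedge\dots\wedge dt_n$, and
$\mfm D'=x_1D'$. So $dy_i\in x_1\Omega^1_{D'}+D'dx_1$ for all $i$. The
module $\Omega^n_A$ is generated by products with at least $d$ factors
$dy_i$. Hence $\mfm\,\Omega^n_A$ maps into $x_1^d\,\Omega^n_{D'}$. For
$\eta\in\mfm\,\Omega^a_A$ it follows that
$\langle\eta,\beta\rangle\in S\cap x_1D=\mfn$.
\end{proof}

\begin{prop}\label{prop:factor}
Let $y\in\mfm$, and let $a\ge0$ be $r-2$ or $r-1$. There are finitely many
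forms $\alpha_i\in\Omega^{a+1}_+$ and $\beta_i\in\Omega^{n-a}_A$ such that
\[
dy\wedge\eta=\sum_i\langle\eta,\beta_i\rangle\,\alpha_i
\qquad\text{for all }\eta\in\Omega^a_A.
\]
In particular,
$\mfm\,dy\wedge\Omega^a_A\subset\mfn\,\Omega^{a+1}_A$.
\end{prop}

\begin{proof}
Put $b=n-a$, so that $a+1\le r$ and $b\le r+1$. Let $\overline\Omega{}^b$
be $\Omega^b_A$ modulo torsion. From \eqref{eq:hkr} we get maps
\[
HH_+(A)\to\Omega^{a+1}_+[a+1],\qquad HH(A)\to\overline\Omega{}^b[b].
\]
Both are zero on $\cF(A)$. This is because $\pi_i\cF(A)=0$ for $i\le r$,
while $\pi_{r+1}\cF(A)$ is a torsion module by Corollary \ref{cor:F}(c).
So they extend to $A$-linear maps on $\uH_+(A)$ and $\uH(A)$.

Choose an integral affine \'etale neighborhood $X$ on which $y$ and the
$t_i$ are defined, with $y$ vanishing on $X_s$. The class $\delta$ of
Proposition \ref{prop:diagonal} maps to
$\pi_{n+1}(\uH_+(A)\otimes_S\uH(A))$. Applying the two extended maps, we
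obtain an element
\[
\sum_i\alpha_i\otimes\beta_i\in
\Omega^{a+1}_+\otimes_S\overline\Omega{}^b.
\]
Since $L$ is generated by $L_0$ and $k(X)$, the idempotent $\epsilon$
maps to the diagonal idempotent of $L\otimes_{L_0}L$. That idempotent is
$\sum_lu_l\otimes u_l^*$, where $(u_l)$ and $(u_l^*)$ are dual bases for
the trace form. Expanding $dz_1\wedge\dots\wedge dz_n$, we find that over
$L_0$ our element becomes
\[
\pm\sum_l\sum_{|I|=a}\operatorname{sgn}(I,I^c)\,
(u_l\,dy\wedge dt_I)\otimes(u_l^*\,dt_{I^c}).
\]
We absorb the overall sign into the $\alpha_i$. For $\eta=f\,dt_I$ we then
get
\[
\sum_i\langle\eta,\beta_i\rangle\,\alpha_i
=\sum_l\Tr(fu_l^*)\,u_l\,dy\wedge dt_I=dy\wedge\eta.
\]
So the asserted identity holds in $\Omega^{a+1}_L$. For
$\eta\in\Omega^a_A$ both sides lie in $\Omega^{a+1}_+$, by
Lemma \ref{lem:trace}, and so they are equal by Lemma \ref{lem:torsion}.
The last assertion follows from Lemma \ref{lem:trace}.
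\end{proof}

\begin{prop}\label{prop:isolated}
No ring $A$ as above satisfies \eqref{eq:hyp}.
\end{prop}

\begin{proof}
Put $U=\mfm/\mfm^2$, and let $U_0\subset U$ be spanned by $x_1,\dots,x_d$.

Suppose first that $\rho\ge r-1$. Choosing a coefficient field containing
$k(s_1,\dots,s_\rho)$, we write $A/\mfm^3=F[y]/(J+(y)^3)$, where $J$ is a
space of quadratic forms. Grade the differential forms of this ring by
giving $y_i$ and $dy_i$ weight one. Take the part of an $r$-form which
has the shape
$\sum c_{il}\,y_i\,dy_l\wedge ds_1\wedge\dots\wedge ds_{r-1}$, and send it
to $\sum c_{il}\,y_i\otimes y_l$. This defines a map
\[
\Omega^r_A\to(U\otimes_FU)/dJ,
\]
where $d$ is the differential relative to $F$. It carries
$\mfn\,\Omega^r_A$ into the image of $U_0\otimes_F U$. So
Proposition \ref{prop:factor}, with $a=r-1$, gives
\[
U\otimes_FU=U_0\otimes_FU+dJ.
\]
The elements of $dJ$ are symmetric tensors. Hence every tensor in
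$(U/U_0)^{\otimes2}$ is symmetric, and $N=d+1$. Counting dimensions now
gives $\dim J\ge N\ge2$. But the completion of $A$ is reduced and
equidimensional, of embedding codimension one. So it is a hypersurface,
and $\dim J\le1$. This is a contradiction.

Now suppose that $\rho\le r-2$, so that $N>d\ge r+1$. Then
$\Omega^r_A=\Omega^r_+$ is torsion free, and
$\Omega^{r-1}_A=\sum_i dy_i\wedge\Omega^{r-2}_A$.
Proposition \ref{prop:factor}, with $a=r-2$, shows that
$\mfm\,\Omega^{r-1}_A=\mfn\,\Omega^{r-1}_A$. Let
$T=\Omega^1_A\otimes_AF$; it contains $U$ and has dimension $m=N+\rho$. We
have shown that $\Omega^{r-1}_A/\mfn=\bigwedge^{r-1}T$. Hence
$\Omega^{r-1}_A$ has minimal generators $\eta_1,\dots,\eta_e$ over $S$,
where $e=\binom m{r-1}$. Consider the map
\[
\lambda:\Omega^r_A\to S^e,\qquad
\lambda(\beta)=
\bigl(\langle\eta_1,\beta\rangle,\dots,\langle\eta_e,\beta\rangle\bigr).
\]
It is injective, since its source is torsion free and the pairing is
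perfect over $L_0$.

We claim that $\lambda$ is onto. If not, Nakayama's lemma gives a form
$\eta\in\Omega^{r-1}_A$ with nonzero image
$\overline\eta\in\bigwedge^{r-1}T$ such that
$\langle\eta,\Omega^r_A\rangle\subset\mfn$. By
Proposition \ref{prop:factor}, with $a=r-1$, we have
$u\wedge\overline\eta=0$ for every $u\in U$. A nonzero element of
$\bigwedge^*T$ with this property has degree at least $\dim U=N$. Since
$N>r-1$, this proves the claim.

Thus $\Omega^r_A$ is generated by $e$ elements, and so
$\binom mr\le\binom m{r-1}$. This means that $m\le2r-1=n$, that is,
$N\le d$. Again we have a contradiction.
\end{proof}

Applying the following theorem to the local rings of $X$ proves
Theorem \ref{thm A}. The field $k$ is again any perfect field of
characteristic $p$.

\begin{thm}\label{thm:local}
Let $B$ be a local ring essentially of finite type over $k$. Let $n$ be
the sum of $\dim B$ and the transcendence degree of its residue field
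over $k$. If $B$ is $K_q$-regular for some $q$ with $n/2+1<q<p$, then $B$
is regular.
\end{thm}

\begin{proof}
Put $r=q-1$, so that $r\ge1$, $n\le2r-1$ and $p>r+1$. By
Corollary \ref{cor:F}(a), $\pi_i\cF(B)=0$ for $i\le r$. By
Corollary \ref{cor:F}(c), this vanishing is inherited by polynomial rings
and by ind-\'etale algebras over $B$.

Suppose that $B$ is singular. Localizing at a generic point of the
singular locus does not increase $n$, so we may assume that the punctured
spectrum is regular. Adjoining variables, and localizing at the extension
of the maximal ideal, we may also assume that $n=2r-1$. Let $A$ be the
strict henselization. It contains the algebraic closure of $k$, and
replacing $k$ by that field does not change $\cF(A)$. Then $A$ satisfies
\eqref{eq:hyp}, contrary to Proposition \ref{prop:isolated}.
\end{proof}

\begin{rem}
Theorem \ref{thm:local} also applies over imperfect fields which are
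finitely generated over $k$. If such a field has transcendence degree
$\tau$ over $k$, then a $d$-dimensional affine scheme of finite type over
it is regular provided that it is $K_q$-regular for some $q$ with
$(d+\tau)/2+1<q<p$.
\end{rem}

\begin{question}
Is the hypothesis $q<p$ necessary? Sections
\ref{sec:HH}--\ref{sec:diagonal} hold in every positive characteristic.
The hypothesis enters only through \eqref{eq:hkr} and
Lemma \ref{lem:torsion}, where differential forms are split off from
Hochschild homology. In small characteristic there is no such natural
splitting in general \cite{ABM}.
\end{question}

\begin{question}
Can $n$ be replaced by $\dim B$ in Theorem \ref{thm:local}? That would
bound the codimension of the singular locus, as \cite[Theorem 0.3]{HW}
does. Our proof takes the diagonal over a perfect field, and this is why
the residue field contributes to $n$. The strongest statement one could
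hope for is that every $K_2$-regular algebra of finite type over a field
is regular. We have neither a proof of this nor a counterexample.
\end{question}

\begin{thebibliography}{CHWW}

\bibitem[ABM]{ABM} B. Antieau, B. Bhatt and A. Mathew,
Counterexamples to Hochschild--Kostant--Rosenberg in characteristic $p$,
{\it Forum Math. Sigma} 9 (2021).

\bibitem[AD]{AD} B. Antieau and R. Datta,
Valuation rings are derived splinters, {\it Math. Z.} 299 (2021).

\bibitem[AMM]{AMM} B. Antieau, A. Mathew and M. Morrow,
On the $K$-theory of smooth toric algebras, arXiv:2203.06495.

\bibitem[AN]{AN} B. Antieau and T. Nikolaus,
Cartier modules and cyclotomic spectra,
{\it J. Amer. Math. Soc.} 34 (2021).

\bibitem[BMS]{BMS} B. Bhatt, M. Morrow and P. Scholze,
Topological Hochschild homology and integral $p$-adic Hodge theory,
{\it Publ. Math. IH\'ES} 129 (2019).

\bibitem[CHWW]{CHWW} G. Corti\~nas, C. Haesemeyer, M. Walker and
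C. Weibel, Bass' $NK$ groups and $cdh$-fibrant Hochschild homology,
{\it Invent. Math.} 181 (2010).

\bibitem[CHW]{CHW} G. Corti\~nas, C. Haesemeyer and C. Weibel,
$K$-regularity, $cdh$-fibrant Hochschild homology, and a conjecture of
Vorst, {\it J. Amer. Math. Soc.} 21 (2008).

\bibitem[EHIK]{EHIK} E. Elmanto, M. Hoyois, R. Iwasa and S. Kelly,
Cdh descent, cdarc descent, and Milnor excision,
{\it Math. Ann.} 379 (2021).

\bibitem[GR]{GR} O. Gabber and L. Ramero, {\it Almost ring theory},
Lecture Notes in Math. 1800, Springer, 2003.

\bibitem[GH]{GH} T. Geisser and L. Hesselholt,
On a conjecture of Vorst, {\it Math. Z.} 270 (2012).

\bibitem[HH]{HH} C. Haesemeyer and G. Henderson-Walshe,
$K_2$-regularity is equivalent to smoothness for toric varieties,
arXiv:2608.27761.

\bibitem[HW]{HW} C. Haesemeyer and C. Weibel,
$K_2$-regularity and normality, arXiv:2501.01567.

\bibitem[KST]{KST} M. Kerz, F. Strunk and G. Tamme,
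Towards Vorst's conjecture in positive characteristic,
{\it Compos. Math.} 157 (2021).

\bibitem[LaT]{LT} M. Land and G. Tamme,
On the $K$-theory of pullbacks, {\it Ann. of Math.} 190 (2019).

\bibitem[LiT]{LipT} J. Lipman and B. Teissier,
Pseudo-rational local rings and a theorem of Brian\c con--Skoda about
integral closures of ideals, {\it Michigan Math. J.} 28 (1981).

\bibitem[MP]{MP} M. Musta\c t\u a and M. Popa,
Hodge filtration on local cohomology, Du Bois complex and local
cohomological dimension, {\it Forum Math. Pi} 10 (2022).

\bibitem[NS]{NS} T. Nikolaus and P. Scholze,
On topological cyclic homology, {\it Acta Math.} 221 (2018).

\bibitem[SS]{SS} M. Satriano and W. Shen,
$K$-regularity for finite quotient singularities, arXiv:2609.21043.

\bibitem[She]{Shen} W. Shen,
On higher Du Bois singularities and $K$-regularity, arXiv:2504.12402.

\bibitem[Shk]{Shk} D. Shklyarov,
Hirzebruch--Riemann--Roch-type formula for DG algebras,
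{\it Proc. London Math. Soc.} 106 (2013).

\bibitem[T]{Temkin} M. Temkin,
Inseparable local uniformization, {\it J. Algebra} 373 (2013).

\bibitem[V]{Vorst} T. Vorst,
Localization of the $K$-theory of polynomial extensions,
{\it Math. Ann.} 244 (1979).

\bibitem[W]{WK} C. Weibel, {\it The $K$-book},
Grad. Stud. Math. 145, Amer. Math. Soc., 2013.

\end{thebibliography}

\end{document}
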